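\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}

\def\AA{\mathbb A}\def\BB{\mathbb B}\def\CC{\mathbb C}\def\FF{\mathbb F}
\def\QQ{\mathbb Q}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cK{\mathcal K}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\cQ{\mathcal Q}\def\cV{\mathcal V}
\def\bQ{\mathbf Q}\def\bR{\mathbf R}\def\sC{\mathsf C}\def\sP{\mathsf P}
\def\dG{G^\vee}\def\pD{{}^pD}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\IndPerf}{IndPerf}
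\DeclareMathOperator{\IndCoh}{IndCoh}\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\cov}{cov}\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Av}{Av}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\colim}{colim}

\title[Integral spectral action and generic vanishing]{Integral spectral action and generic vanishing in Betti Geometric Langlands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective complex curve and $G$ a reductive group. Nadler and Yun made perfect complexes on $\Loc_{\dG}(X)$ act on nilpotent sheaves on $\Bun_G(X)$, with coefficients in a field of characteristic zero. We construct this action over $\ZZ$ for every $G$: the centre may be disconnected, and no prime is inverted. In genus at least two we show that acting on the Whittaker sheaf is fully faithful over $\ZZ$. The main ingredient is a nonabelian form of generic vanishing. It says that projecting a constructible sheaf onto nilpotent sheaves lowers perverse degrees by at most the dimension of the Hitchin base. We prove it by quantizing the Hitchin flows.
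\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation: coefficients in Betti Geometric Langlands}

Let $G$ be a connected complex reductive group and $X$ a smooth connected projective complex curve of genus $g$. For a commutative noetherian ring $E$ of finite global dimension, let
\[
\cA_E=\Sh_{\cN}(\Bun_G(X),E)
\]
be the category of complexes of sheaves with singular support in the global nilpotent cone $\cN$. Let $\Loc$ be the derived stack over $\ZZ$ of Betti $\dG$-local systems on $X$.

Ben-Zvi and Nadler \cite{BN} conjectured a description of $\cA_E$ by coherent sheaves on $\Loc_E$. Nadler and Yun \cite[Theorem 1.3.1]{NY} proved that the Hecke functors extend to an action of $\Perf(\Loc_E)$ on $\cA_E$ when $E$ is a field of characteristic zero. In positive characteristic they obtained excursion operators, but no categorical action.

In characteristic zero the action was studied further in \cite{GKRV,AGKRRV}, and the conjecture is now a theorem \cite{GLC}. Its proof passes through $D$-modules, so it does not see torsion. With integral coefficients, the closest earlier work is the spectral action of Fargues and Scholze \cite[Chapter X]{FS} for the Fargues--Fontaine curve. It is constructed at the primes not dividing $|\pi_0Z(G)|$.

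We prove three results: a vanishing theorem, the existence of the action for all $G$ and $E$, and the freeness of the action on the Whittaker sheaf.

\subsection{Amplitude of the nilpotent projection}

Let $\sP$ be the left adjoint of the inclusion of $\cA_E$ into all sheaves on $\Bun_G(X)$. Let $\nu$ be the dimension of the Hitchin base.

\begin{theorem}[Generic vanishing]\label{A}
Let $E$ be any field. If $\cF\in\pD^{\ge0}$ is a constructible complex on $\Bun_G(X)$, with arbitrary singular support, then $\sP(\cF)\in\pD^{\ge-\nu}$.
\end{theorem}

\begin{remark}
For $G=\mathbb G_m$, the functor $\sP$ is essentially the Fourier--Mellin transform on the Jacobian. The theorem then becomes the estimate from which Bhatt, Schnell and Scholze \cite{BSS} deduce generic vanishing. They use that the universal cover of the Jacobian is Stein. In our proof its role is played by the vector space $\CC^\nu$ of Hitchin flows.

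For $G$ semisimple and $g\ge2$ the bound is attained, and it implies that $\cA_\ZZ$ is the derived category of its perverse heart (Remark~\ref{r:sharp}).
\end{remark}

\subsection{Integral spectral action}

\begin{theorem}\label{B}
For every $G$, $X$ and $E$ there is an $E$-linear tensor action
\[
\Perf(\Loc_E)\curvearrowright\cA_E,\qquad(\cV,\cF)\mapsto\cV*\cF .
\]
The tautological bundle attached to a point $x\in X$ and a representation of $\dG$ acts by the corresponding Hecke functor at $x$. If $E$ is a field of characteristic zero, this is the action of \cite{NY}.
\end{theorem}

\begin{remark}
When $|\pi_0Z(G)|$ is invertible in $E$, this follows by combining \cite{NY} with the method of \cite{FS}. At the other primes, representations of $\dG$ fail to generate even $\Perf(\dG/\dG)$ \cite[\S VIII.5]{FS}, and that method does not apply. We enlarge the supply of Hecke functors by using a quotient of $G$ with connected centre and grading by central gerbes. Such a grading is used in characteristic zero in \cite[Part V]{GLC}.
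\end{remark}

\subsection{Action on the Whittaker sheaf}

Let $W\in\cA_E$ be the nilpotent Whittaker sheaf (\S\ref{ss:whit}).

\begin{theorem}\label{C}
Let $g\ge2$. For every $G$ and $E$, the functor
\[
\IndPerf(\Loc_E)\longrightarrow\cA_E,\qquad\cV\mapsto\cV*W,
\]
is fully faithful.
\end{theorem}

This is an integral form of the tempered part of the Betti equivalence. It includes, for instance, $\mathrm{SL}_n$ at the primes dividing $n$, and $\mathrm{Sp}_{2n}$ and $\mathrm{Spin}_n$ at $2$.

\begin{cor}\label{D}
Let $g\ge2$.
\begin{enumerate}
\item The map $\Gamma(\Loc_E,\cO)\to\End(W)$ is an isomorphism. Hence the ring $H^0(\Loc_E,\cO)$ is a retract of the centre of $\cA_E$.
\item Every $\sigma\in\Loc(E)$ is the eigenvalue of a Hecke eigensheaf in $\cA_E$ whose Whittaker coefficient is $E$.
\end{enumerate}
\end{cor}

We deduce Theorem~\ref{C} from its known characteristic zero case. Theorem~\ref{A} excludes torsion in the relevant Hom complexes, and \'etale eigensheaves identify the resulting lattices.

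\begin{remark}
The full conjecture would describe all of $\cA_\ZZ$ by ind-coherent sheaves. We do not prove this, and we do not prove Theorem~\ref{C} for $g\le1$.
\end{remark}

\section{Notation}

All functors are derived. \emph{Connective} means concentrated in cohomological degrees $\le0$. Small categories are \emph{generated} under shifts, cones and retracts. A \emph{constructible} complex is bounded, with finitely generated stalks, on each finite type open substack. As in \cite{NY}, we use the results of \cite{KS} for unbounded complexes by means of \cite{RS}.

\subsection{Automorphic side}

Write $\Bun=\Bun_G(X)$ and $\cA=\cA_\ZZ$, so that $\cA_E=\cA\otimes E$. For $g\ge2$,
\begin{equation}\label{e:nu}
\nu=\dim\Bun+\dim Z(G).
\end{equation}

Let $u:M\to\Bun$ be smooth of relative dimension $e$, with $M$ affine. Let $\varphi$ be a regular function vanishing at $y\in M$. Suppose that the graph of $d\varphi$ meets the pullback of $\cN$ transversally at a smooth point over $y$. The associated \emph{microstalk} is
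\[
\mu(\cF)=\Gamma_{\{\re\varphi\ge0\}}(u^*\cF[e])_y .
\]
On $\cA_E$ microstalks preserve limits and colimits and are exact for the perverse $t$-structure. Those taken on any atlas are jointly conservative \cite[\S\S7.5, 10.3]{KS}.

For $c\in\AA^1$, let $\Psi_c$ be the $*$-extension of the constant sheaf from $\AA^1\setminus\{c\}$. If $\cM$ is locally constant near $c$, then $\Hom(\Psi_c,\cM)$ is the fibre of $\Gamma(\AA^1,\cM)\to\cM_c$.

Choose a splitting $Z(G)=Z^\circ\times Z$ with $Z^\circ$ a torus and $Z$ finite. Put $\sC^\circ=C_*(Z^\circ,\ZZ)$ and $\sC=\sC^\circ\otimes\ZZ[Z]$. The action of $BZ(G)$ on $\Bun$ makes $\Sh(\Bun)$, $\cA$ and $\sP$ linear over $\sC$. For a field $k$, a character $\zeta:Z\to k^\times$ defines a $\sC$-algebra $k_\zeta$.

\subsection{Spectral side}

Let $H$ be the dual group of $G/Z$ over $\ZZ$. Its derived group $H_0$ is simply connected. We have $\dG=H/\pi$, where $\pi=\Spec\ZZ[Z]$ is central in $H_0$. Let $c:H^{2g}\to H_0$ be the product of the $g$ commutators, and form the derived fibre products
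\[
Y'=H^{2g}\times_{H_0}\pi,\qquad Y=H^{2g}\times_H\pi=Y'\times\Spec\sC^\circ .
\]
Here $\Spec\sC^\circ$ is the self-intersection of the identity in the torus $H/H_0$, which is dual to $Z^\circ$. Then
\[
\Loc=Y/K,\qquad K=\dG\times\pi^{2g}.
\]
In particular $\Loc$ lies over $\Spec\sC$. Let $Y_\zeta$ be the fibre of $Y'$ over $\zeta\in\pi(k)$.

A \emph{tilting bundle} on $\Loc$ is the bundle attached to a representation $T\otimes L_\gamma$ of $K$. Here $T$ is a tilting module for $\dG$ over $\ZZ$ \cite[II.E]{J}, and $L_\gamma$ is the character of $\pi^{2g}$ given by $\gamma\in Z^{2g}$. Put $\bR=\IndPerf(BH)$.

\section{Spectral constructions}

\subsection{Perfect complexes}

We use the following result of \cite[\S VIII.5]{FS}. It is elementary in characteristic zero.

\begin{theorem}[Fargues--Scholze]\label{FS}
Let $H'$ be a connected reductive group with simply connected derived group over an algebraically closed field, acting on itself by conjugation.
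\begin{enumerate}
\item Representations of $H'$ generate $\Perf(H'/H')$.
\item Let $S\to H'$ be an equivariant map from an affine scheme of finite type, with derived fibre $S_1$ over $1$. If $\cO(S)$ has a good filtration and representations generate $\Perf(S/H')$, then they generate $\Perf(S_1/H')$.
\end{enumerate}
\end{theorem}

\begin{prop}\label{p:perf}
\begin{enumerate}
\item $\IndPerf(Y/H)$ is the category of modules in $\bR$ over the algebra $\cO(H^{2g})\otimes_{\cO(H)}\cO(\pi)$, with the tensor product formed in $\bR$.
\item Tilting bundles generate $\Perf(\Loc_E)$. In particular $\IndPerf(\Loc_E)=\IndPerf(\Loc)\otimes E$.
\item For a tilting bundle $\cV$, the complex $\Gamma(\Loc,\cV)$ is connective, and $\Gamma(\Loc,\cV)\otimes_\sC k_\zeta=\Gamma(Y_\zeta/K,\cV)$.
\end{enumerate}
\end{prop}

\begin{proof}
Generation over $E$ can be checked over the algebraic closures of its residue fields. Indeed, if it holds there, an ind-object right orthogonal to the generators vanishes after each such base change, and so vanishes. Thus tilting modules generate $\Perf(B\dG_E)$, and Theorem~\ref{FS}(1) holds for $H$ over $\ZZ$.

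We claim that representations generate $\Perf(Y/H)$ over an algebraically closed field. Embed $\pi$ in a torus $T'$ and put $H'=(H\times T')/\pi$. Then $Y$ is the derived fibre over $1$ of
\[
S=H^{2g}\times T'\longrightarrow H',\qquad(a,t)\mapsto c(a)t^{-1}.
\]
Both $H$ and $H'$ act through their common adjoint group. Decomposing by central characters shows that the generation statements for the two groups are equivalent. The diagonal of the group $S$ is pulled back from $1\in S$, so by Theorem~\ref{FS}(1) its structure sheaf is built from representations. Using it as the kernel of the identity functor shows that representations generate $\Perf(S/H)$. Since $\cO(S)$ has a good filtration \cite[II.4]{J}, Theorem~\ref{FS}(2) gives the claim.

For (2), take the summand of $\Perf(Y/H)$ on which $\pi$ acts trivially, and push forward along the $\pi^{2g}$-torsor $Y/\dG\to\Loc$.

The $\cO(H)$-module $\cO(\pi)$ is perfect, hence built from finitely many modules $V\otimes\cO(H)$. So the tensor product in (1) is $\cO(Y)$. With the claim, this proves (1). The same reasoning with $k_\zeta$ in place of $\cO(\pi)$ gives the base change formula in (3). Finally, by (1), $\Gamma(\Loc,T\otimes L_\gamma)$ is a summand of the realization of the bar complex with terms $\Gamma(BH,T\otimes\cO(H^{2g+n}))\otimes\cO(\pi)$. These lie in degree zero, because $T\otimes\cO(H^{2g+n})$ has a good filtration.
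\end{proof}

\subsection{Irreducible local systems}

A local system is \emph{irreducible} if its monodromy lies in no proper parabolic subgroup.

\begin{lemma}\label{l:irr}
Let $g\ge2$, $k=\overline\FF_p$ and $\zeta\in\pi(k)$.
\begin{enumerate}
\item $Y_\zeta$ is a classical integral scheme.
\item Every $k$-point in some dense open subset of $Y_\zeta$ lifts to a point of $Y'$ over the integers of a finite extension of $\QQ_p$, with irreducible generic fibre.
\item For every nonzero section $s$ of a vector bundle on $Y_\zeta/K$, there is a section $s'$ of the dual bundle with $\langle s',s\rangle\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the formula of Frobenius, the fibre $c^{-1}(\zeta)\cap H_0^{2g}$ has
\[
|H_0(\FF_q)|^{2g-1}\sum_\chi\chi(\zeta)\chi(1)^{1-2g}
\]
points over $\FF_q$, where $\chi$ runs over the irreducible characters of $H_0(\FF_q)$. By \cite[Theorem 1.1]{LS}, applied to the simple factors, $\sum_{\chi\ne1}\chi(1)^{-2}\to0$ as $q\to\infty$. By Lang--Weil, the fibre has dimension $(2g-1)\dim H_0$ and just one component of that dimension. It has no smaller component, being locally cut out by $\dim H_0$ equations. As $H$ is isogenous to the product of $H_0$ and a torus, $Y_\zeta$ is a classical irreducible local complete intersection.

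Over an uncountable algebraically closed extension of $k$, choose $a_1\in H_0$ topologically generating a maximal torus. Choose $b_1\in H_0$ outside the finitely many proper reduced closed subgroups containing that torus. Every element of $H_0$ is a commutator \cite{Ree} and $g\ge2$, so $(a_1,b_1)$ extends to a point $\sigma$ of $Y_\zeta$ with image dense in $H_0$. The cokernel of $dc$ at $\sigma$ is the space of $H_0$-coinvariants of $\operatorname{Lie}H_0$. It vanishes, since the root vectors and their brackets span $\operatorname{Lie}H_0$. Thus $c$ is smooth at $\sigma$, which proves (1).

Moreover $\sigma$ is irreducible, with trivial scheme-theoretic centralizer in the adjoint group of $\dG$. Irreducible tuples are the stable points for this adjoint group \cite{Ri}, and the action on stable points is proper \cite[Corollary 2.5]{GIT}. So smoothness of $c$, irreducibility and triviality of the centralizer all hold on a dense invariant open subset $Y_\zeta^\circ$. Hensel's lemma now gives (2).

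For (3), choose an invariant function $f\ne0$ vanishing outside $Y_\zeta^\circ$. The locus $f\ne0$ in $Y_\zeta/\pi^{2g}$ is a torsor under the adjoint group over an affine variety \cite[Proposition 0.9]{GIT}. The section $s$ lies in the summand on which the centre of $\dG$ acts trivially, and this summand descends to that variety. Choose $s'$ there and multiply it by a power of $f$.
\end{proof}

\section{Microlocal geometry}

Until \S\ref{ss:proj} the coefficients are a field $k$. We identify holomorphic covectors with their real parts. The extra variable $t\in\RR$ below, with dual variable $\tau$, is Tamarkin's device (see \cite{GS}). Computing a left adjoint by Hamiltonian flows is in the spirit of Kuo \cite{Ku}, and our test sheaves are a variant of the lenses of \cite{GV}.

\subsection{Singular support}

We recall three facts about sheaves on manifolds.

(S1) Let $\Xi\subset T^*M$ be closed, conic, and contain the zero section. If $\cM$ on $M\times M'$ has singular support in $\Xi\times T^*M'$, then $\sing\pr_!(\cM\otimes\cM')\subset\Xi$ for every $\cM'$ pulled back from $M'$. This follows from \cite[6.4.5, 5.4.4]{KS} by exhausting $M'$. In particular, averaging a sheaf over a Lie group preserves any invariant bound $\Xi$.

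(S2) Let $V$ be a vector space and $\cM$ a sheaf on $M\times V$. Every $p\in\sing\pr_!\cM$ is a limit of covectors $p_n$ with $(p_n,v_n,\eta_n)\in\sing\cM$ and $\eta_n\to0$ \cite[Theorem 1.16]{GS}.

(S3) Let $B$ be a ball about $0$. Let $(H_b)_{b\in B}$ be a smooth family of functions on $T^*M$, supported in a fixed compact set, with $H_0=0$. The time-one flows of $\tau H_b(\xi/\tau)$ act on the complement of the zero section in $T^*(M\times\RR)$. The \emph{movie} of a conic subset is its image in $T^*(M\times\RR\times B)$ under the conic Lagrangian correspondence of this family. By \cite[Theorem 3.7, Remark 3.9, Propositions 3.12, A.6]{GKS}, a sheaf $D$ on $M\times\RR$ extends from $b=0$ to a sheaf on $M\times\RR\times B$ whose nonzero singular support is the movie of that of $D$. The extension is given by a kernel. It is unique among extensions whose nonzero singular support lies in the movie of the whole space.

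\subsection{Hitchin flows}

Fix $x_\infty\in X$. Let $\Bun_n$ classify bundles trivialized along $nx_\infty$. It is a torsor over $\Bun$ under the jet group $G_n$. Its covectors are Higgs fields with a pole of order at most $n$ at $x_\infty$. For $U\subset\Bun$ open of finite type and $n\gg0$, the preimage of $U$ in $\Bun_n$ is a smooth variety. We call it a \emph{chart}.

By Serre duality there are linear coordinates on the Hitchin base of the form
\[
h_j(\phi)=\int_X\beta_j\,p_j(\phi),\qquad1\le j\le\nu .
\]
Here $p_j$ is an invariant polynomial of degree $m_j$, and $\beta_j$ is a $(0,1)$-form with values in $\omega_X^{1-m_j}$ that vanishes near $x_\infty$. The same formula defines $h:T^*\Bun_n\to\CC^\nu$ for all $n$. As in \cite{Hi}, the Hamiltonian flows of the $h_j$ are
\[
\Phi_b(\bar\partial,\phi)=\Big(\bar\partial+\sum_jb_j\beta_j\,dp_j(\phi),\ \phi\Big),\qquad b\in\CC^\nu .
\]
The field $\phi$ stays holomorphic because $dp_j(\phi)$ centralizes it. So $\Phi$ is a holomorphic action of $\CC^\nu$ on the stack $T^*\Bun_n$. It preserves $h$ and the order of the pole. It commutes with $G_n$ and with pullback to higher level. It need not preserve a chart.

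\subsection{Lenses}

Let $O\subset\CC^m$ be open. Let $f_0\le f_1$ be smooth real functions on $O$ such that $\chi=f_1-f_0$ has compact support, and put $f_s=f_0+s\chi$. The associated \emph{lens} and its compact set of covectors are
\[
D=k_{\{f_0(y)<t\le f_1(y)\}},\qquad\cov(D)=\{-df_s(y):y\in\operatorname{supp}\chi,\ 0\le s\le1\}.
\]
A nonzero covector $(\xi,\tau)\in\sing D$ has $\tau\ne0$ and $\xi/\tau\in\cov(D)$.

A \emph{tangency} of $D$ with a sheaf $\cQ$ on $O\times\RR$ is a pair $(y,s)$ as above such that $d(t-f_s)\in\sing\cQ$ at $(y,f_s(y))$. Suppose that there are finitely many, none with $s\in\{0,1\}$. Then they lie in $\{\chi>0\}$. By the microlocal Morse lemma \cite[2.7.2, \S5.4]{KS}, $\Gamma_c(D\otimes\cQ)$ is an iterated extension of the \emph{Morse groups} $\Gamma_{\{t\ge f_s\}}(\cQ)_{(y,f_s(y))}$.

\subsubsection{Adding variables}
Let $V$ be a complex vector space or a ball in one. Let $w\ge0$ be a radial exhaustion of $V$ with $w(0)=0$ and no other critical point. Let $\kappa:\RR\to[0,1]$ be smooth and nonincreasing, equal to $1$ near $0$ and to $0$ near $+\infty$. The functions
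\begin{equation}\label{e:stab}
f'_s(y,v)=f_1(y)+w(v)-(1-s)\,\kappa(w(v))\,\chi(y)
\end{equation}
define a lens $D'$ on $O\times V$. The $O$-component of $-df'_s$ lies in $\cov(D)$. The $V$-component of $df'_s$ is $dw$ times a bounded factor $\ge1$. Near $v=0$ we have $f'_s=f_s+w$. The fibre of $\{f'_0<t\le f'_1\}$ over $(y,t)$ is an open ball if $f_0<t\le f_1$. Otherwise it is empty or a half-open shell. Hence
\begin{equation}\label{e:push}
\pr_!D'[2\dim V]\simeq D .
\end{equation}

\subsubsection{Complex Lagrangians}\label{sss:type}
Suppose that, over an open subset of $T^*O$, the part $\tau>0$ of $\sing\cQ$ is the cone over a Legendrian lift of a complex analytic Lagrangian $\Lambda$. By the \emph{type} of $\cQ$ at a smooth point of $\Lambda$ we mean its type with shift $m+\frac12$, in the sense of \cite[7.5.4]{KS}.

The model is $k_{\{y\in L,\ t=\re q(y)\}}[\dim L]$, where $L\subset\CC^m$ is a complex affine subspace and $q$ is a holomorphic polynomial of degree $\le2$ on $L$. It has type $k$. Every complex Lagrangian plane is tangent to the Lagrangian of a model. At a transverse tangency the Morse group depends only on the type and the tangent planes \cite[7.5.3]{KS}. Computing in the model, we find that for type $A$ and test function $t-f$ it equals
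\begin{equation}\label{e:morse}
A[\dim L-i_+],
\end{equation}
where $i_+$ is the number of positive eigenvalues of the Hessian of $(f-\re q)|_L$.

If $f$ is pluriharmonic then $i_+=\dim L$, so the Maslov index vanishes. By \cite[7.5.6]{KS}, the type is therefore locally constant on the smooth locus of $\Lambda$.

\begin{lemma}\label{l:psh}
Let $D$ be a lens on $O=O_1\times\CC^d$. Let $\cQ$ be as in \S\ref{sss:type} near $\cov(D)$, and assume the following.
\begin{enumerate}
\item Locally, $\Lambda$ is the product of a Lagrangian in $T^*O_1$ and the zero section.
\item The type lies in $D^{\ge0}$ outside a nowhere dense analytic subset of $\Lambda$.
\item Near each tangency, $f_s$ is the sum of a strictly plurisubharmonic function on $O_1$ and a function on $\CC^d$ with positive definite Hessian.
\end{enumerate}
Then $\Gamma_c(D\otimes\cQ)\in D^{\ge d}$.
\end{lemma}

\begin{proof}
Add to all $f_s$ a generic real affine function very close to the constant $2^{-j}$. The resulting lenses have colimit $D$. By compactness they satisfy the hypotheses for $j\gg0$. So by Sard's theorem we may assume that the tangencies are finite in number, have $0<s<1$, and are transverse at smooth points where the type lies in $D^{\ge0}$.

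In \eqref{e:morse} we then have $L=L_1\times\CC^d$, with $q$ independent of the second factor. A real subspace of $L_1$ on which the Hessian is nonpositive contains no complex line. Hence $i_+\ge\dim L_1+2d=\dim L+d$.
\end{proof}

\subsection{Analysis of the nilpotent projection}

\begin{proof}[Proof of Theorem~\ref{A}]
Write $\langle\cK,\cF\rangle=\Gamma_c(\Bun,\cK\otimes\cF)$ and $\cF^+=\cF\boxtimes k_{\{t\ge0\}}$. Fix a microstalk $\mu$, given by $(y_0,\varphi)$, on a chart $u_0:M_0\to U_0$ of relative dimension $e$ and level $\ge1$. We will construct $\cK\in\cA_k$ such that:
\begin{enumerate}
\item[(a)] $\langle\cK,\cF\rangle\simeq\mu(\cF)$ for $\cF\in\cA_k$;
\item[(b)] $\langle\cK,\cF\rangle\in D^{\ge-\nu}$ for constructible $\cF\in\pD^{\ge0}$.
\end{enumerate}
This suffices. The dual of $\langle\cK,\cF\rangle$ is $\Hom(\cF,\mathbb D\cK)$, and the Verdier dual $\mathbb D\cK$ is nilpotent. So $\langle\cK,\cF\rangle=\langle\cK,\sP\cF\rangle=\mu(\sP\cF)$.

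\emph{Step 1: a lens for $\mu$.} On a small coordinate ball $O$ about $y_0$, put $f=-\re\varphi+\epsilon|y-y_0|^2$. Let $f_0=f-\delta\theta$ and $f_1=f+\delta\theta$, where $\theta$ is a bump function equal to $1$ near $y_0$, and $0<\delta\ll\epsilon\ll1$. All the $f_s$ are strictly plurisubharmonic. For nilpotent $\cF$, the only possible tangency of this lens $D_0$ with $u_0^*\cF^+$ is $(y_0,\frac12)$. Hence
\begin{equation}\label{e:mu}
\Gamma_c(D_0\otimes u_0^*\cF^+)[e]\simeq\mu(\cF).
\end{equation}

\emph{Step 2: raising the level.} We construct charts $u_i:M_i\to U_i$, with the $U_i$ increasing and exhausting $\Bun$, and lenses $D_i$ on the preimage $O\times\CC^{d_i}\subset M_i$ of $O$, such that
\[
\Phi_b(\cov D_i)\subset T^*M_i\quad\text{for }|b|\le i .
\]
Given $D_i$, choose $U_{i+1}$ so large that $\Phi_b(\cov D_i)$ lies over it for $|b|\le i+1$. This is possible by compactness. Choose a chart $M_{i+1}$ over it, of higher level. Consider the condition on a covector $p$ that $\Phi_b(p)$ lie over $U_{i+1}$ for $|b|\le i+1$, and over $U_i$ for $|b|\le i$. At each level $n$ it is open and $G_n$-invariant, and it holds on $\cov D_i$.

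The map $\Bun_{n+1}\to\Bun_n$ is a torsor under the vector group $\mathfrak g$, so it is trivial over a Stein open set. Raise the level one step at a time by \eqref{e:stab}, with $V=\mathfrak g$ and $w=\epsilon\log(1+|v|^2)$. Since $|dw|\le\epsilon$, the condition persists for small $\epsilon$. This defines $D_{i+1}$.

By construction, a covector in $\cov D_{i+1}$ with vanishing components in the new variables is pulled back from $\cov D_i$. Likewise a covector in $\cov D_i$ without a pole lies over $O\times0$. Near $O\times0$ the functions defining $D_i$ are the $f_s$ plus a function on $\CC^{d_i}$ with positive definite Hessian.

\emph{Step 3: the sheaf $\cK$.} Let $B_i\subset\CC^\nu$ be the open ball of radius $i\ge1$. Apply (S3) to $D_i$ and the Hamiltonians $\re\sum b_jh_j$, multiplied by a cutoff function equal to $1$ near $\bigcup_{|b|\le i}\Phi_b(\cov D_i)$. We obtain $\cD_i$ on $M_i\times\RR\times B_i$, with support proper over $B_i$. The flows commute, so its nonzero singular covectors $(\xi,\tau,\eta)$ satisfy
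\begin{equation}\label{e:movie}
\tau\ne0,\qquad\xi/\tau\in\Phi_b(\cov D_i),\qquad\eta=-\tau\,h(\xi/\tau).
\end{equation}
Away from the projection of $\Phi_b(\cov D_i)$ to $M_i$, the sheaf is constant in $t$, hence zero.

In particular, over $B_i$ the sheaf $\cD_{i+1}$ is supported over $U_i$. Push it forward to $M_i$ and shift by $[2d_{i+1}-2d_i]$. By Step 2 and the estimate for proper direct images, the result satisfies \eqref{e:movie}. By \eqref{e:push} it restricts to $D_i$ at $b=0$. By the uniqueness in (S3), it is $\cD_i$. So the sheaves $u_{i!}\cD_i[e+2d_i]$ glue to a sheaf $\cD$ on $\Bun\times\RR\times\CC^\nu$. Define
\[
\cK=\pr_!(\cD\otimes k_{\{t\ge0\}})[2\nu]\in\Sh(\Bun).
\]
By \eqref{e:movie}, $\sing\cD_i$ lies in the closed conic set
\[
\Xi=\{h_j(\xi)=-\eta_j\tau^{m_j-1}\text{ for all }j\},
\]
which is invariant under the jet group. By (S1) the same bound holds for $u_i^*u_{i!}\cD_i$. Since the $U_i\times B_i$ exhaust, $\sing\cD\subset\Xi$. By (S2), the direct image of $\cD$ along $\CC^\nu$ has singular support in $\cN\times T^*\RR$. By (S1) again, $\cK$ is nilpotent.

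\emph{Step 4: proof of (a).} Let $\cF$ be nilpotent. Introduce a variable $t'\in\RR$ and push $\cD_i\otimes(u_i^*\cF\boxtimes k_{\{t\ge t'\}})$ forward to $B_i\times\RR_{t'}$. The tensor product is noncharacteristic, because $\tau\ne0$ in \eqref{e:movie}. A singular covector of the direct image must come from some $\xi\in\cN$, and so has $\eta=0$. Thus the direct image is constant in $b$. Restricting to $t'=0$, integrating over $\CC^\nu$ and using \eqref{e:mu} gives (a).

\emph{Step 5: proof of (b).} Let $\cF\in\pD^{\ge0}$ be constructible, so that $\cF_i=u_i^*\cF[e+d_i]\in\pD^{\ge0}$. Apply the transpose of the kernel of Step 3 to $\cF_i^+[\nu]$, and call the result $\cQ_i$. It lives on $M_i\times B_i\times\RR$, and
\[
\langle\cK,\cF\rangle=\colim_i\Gamma_c\big((D_i\boxtimes k_{B_i})\otimes\cQ_i\big)[d_i+\nu].
\]
We must show that the $i$-th term, before the shift, lies in $D^{\ge d_i}$.

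Over a neighbourhood of $\cov(D_i)\times T^*B_i$, the sheaf $\cQ_i$ is as in \S\ref{sss:type}, with
\[
\Lambda=\{(p,b,h(p)):\Phi_b(p)\in\sing\cF_i\}.
\]
These covectors $p$ have no pole, and the condition on them is invariant under the jet group. This gives hypothesis (1) of Lemma~\ref{l:psh}, with $O_1=O\times B_i$.

At a generic point $p'\in\sing\cF_i$ the type of $\cF_i^+$ lies in $D^{\ge0}$ \cite[10.3.12]{KS}. Since $\cQ_i|_{b=0}=\cF_i^+[\nu]$, the sheaf $\cQ_i$ has the same type at $(p',0,h(p'))$ \cite[7.5.13]{KS}. If $\Phi_b(p)=p'$, the path $r\mapsto(\Phi_{-rb}(p'),rb,h(p'))$ joins this point to $(p,b,h(p))$. It runs through smooth points, in the region where the cutoff is $1$. By \S\ref{sss:type} the type is constant along it. This gives hypothesis (2).

Now apply \eqref{e:stab} to $D_i$ with $V=B_i$, $w=-\epsilon\log(1-|b|^2/i^2)$ and $\kappa=1$ on $[0,R]$. As $R\to\infty$ and then $\epsilon\to0$, these lenses have colimit $D_i\boxtimes k_{B_i}$. At a tangency, $|dw|$ is at most the maximum of $|h|$ on $\cov D_i$. But $|dw|\to\infty$ at the boundary of $B_i$. So for fixed $\epsilon$ and large $R$, all tangencies lie in $\{w<R\}$. They also lie over $O\times0\subset O\times\CC^{d_i}$, by Step 2. As $w$ is strictly plurisubharmonic, hypothesis (3) holds. Lemma~\ref{l:psh} completes the proof.
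\end{proof}

\subsection{Projective objects}\label{ss:proj}

Let $P_\mu\in\cA$ corepresent the microstalk $\mu$. Let $\cP\subset\cA$ consist of the retracts of finite sums of the $P_\mu$. These are compact generators of $\cA$ lying in $\pD^{\le0}$, and the Hom complexes between them are connective.

\begin{prop}\label{p:flat}
Let $g\ge2$ and $P,P'\in\cP$. Then $\Hom(P,P')\otimes_\sC k_\zeta$ lies in degree zero, for every field $k$ and every $\zeta$.
\end{prop}

\begin{proof}
It suffices to show $P_\mu\otimes_\sC k_\zeta\in\pD^{\ge0}$. Let $\mu$ be given by $u:M\to\Bun$ and $(y,\varphi)$, and let $c\in\AA^1$ be general. For $\cF\in\cA$, the complex $\Hom(\Psi_c,\varphi_*u^*\cF[e])$ is the direct sum of the vanishing cycles of $\varphi_*u^*\cF[e]$ at finitely many points. Compute those at $0$ on a relative compactification of $\varphi$. Since $y$ is an isolated critical point, $\mu(\cF)$ splits off, functorially in $\cF$. Thus $P_\mu$ is a retract of
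\[
\sP(u_!\cF_0)[-\dim\Bun],\qquad\cF_0=\varphi^*\Psi_c[\dim M].
\]
The map $u$ extends to an affine morphism $\bar u:M\times BZ(G)\to\Bun$. With $z=\dim Z(G)$,
\[
u_!\cF_0\otimes_\sC k_\zeta=\bar u_!(\cF_0\boxtimes k_\zeta)[-2z].
\]
The sheaf $\cF_0\boxtimes k_\zeta[-z]$ is perverse, so by Artin vanishing this complex lies in $\pD^{\ge z}$. Now apply Theorem~\ref{A} and \eqref{e:nu}.
\end{proof}

\begin{remark}\label{r:sharp}
Let $G$ be semisimple and $g\ge2$. By the proposition, each $\Hom(P,P')$ is a torsion-free group in degree zero. So $\cA$ is the derived category of its heart, the category of modules over the additive category $\cP$. Also $\sP(u_!\cF_0\otimes k)$ has the nonzero summand $P_\mu\otimes k[\nu]$, so Theorem~\ref{A} is sharp.
\end{remark}

\begin{lemma}\label{l:proj}
Let $Q\in\cA$ be compact. If $\Hom(Q,-)$ is $t$-exact on $\cA_k$ for every prime field $k$, then $Q\in\cP$.
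\end{lemma}

\begin{proof}
The perfect $\cP$-modules $\Hom(-,Q)$ and $\Hom(Q,-)$ become connective over every prime field. The top cohomology of each is finitely generated over $H^0\cP$. If it were in positive degree, it would be killed by an integer and divisible by every prime, hence zero. So both modules are connective. Choose $P\to Q$ surjective on ${}^pH^0$, with $P\in\cP$. It splits because $\Hom(Q,-)$ is right $t$-exact.
\end{proof}

\section{Integral spectral action}

By Proposition~\ref{p:perf}(2), it suffices to prove Theorem~\ref{B} over $\ZZ$.

\subsection{Categories graded by gerbes}

Let $\BB$ be the commutative group in spaces attached to the chain complex $C_*(X,Z)$. A \emph{graded category} is a functor from $\BB$ to presentable $\ZZ$-linear stable categories. Graded categories are tensored by Day convolution, and evaluation at $0\in\BB$ is lax monoidal.

The characters of $\pi$ grade $\bR$ by $Z$. Pushing forward along $a\mapsto a\cdot x$ gives a commutative algebra $\bR_x$ in graded categories, locally constant in $x\in X$. Put
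\[
\bQ=\colim_{x\in X}\bR_x=\colim_{(x_i)_{i\in I}}\ \bigotimes_{i\in I}\bR_{x_i}.
\]
The first colimit is in commutative algebras. The second runs over finite sets mapping to the homotopy type of $X$. It is sifted, so it is also a colimit of associative algebras.

\begin{prop}\label{p:Q}
There is a tensor equivalence $\bQ(0)\simeq\IndPerf(\Loc)$.
\end{prop}

\begin{proof}
The obstruction to lifting a $\dG$-local system to $H$ is a $\pi$-gerbe on $X$. Pairing it with $\beta\in\BB$ gives a $\mathbb G_m$-gerbe on $\Loc$, additively in $\beta$. Let $\bQ'(\beta)$ be the ind-completion of the category of perfect complexes twisted by this gerbe. Then $\bQ'$ is a commutative algebra. Evaluation at points of $X$ gives maps $\bR_x\to\bQ'$, hence a map $\bQ\to\bQ'$. We show that it is an equivalence.

The standard cell structure of $X$ splits $\BB$ as $Z\times BZ^{2g}\times B^2Z$. So a graded category is a $Z$-graded module over $\mathrm{QCoh}(\pi\times B\pi^{2g})$. Let $\Theta$ forget the $Z$-grading and take base change along $\pi\to\pi\times B\pi^{2g}$. This functor is symmetric monoidal, preserves colimits, and is conservative. Since representations generate $\Perf(Y/H)$, we have $\Theta\bQ'=\IndPerf(Y/H)$.

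The categories $\Theta\bR_x$ form a local system on $X$ with fibre $\bR\otimes\cO(\pi)$. It is trivial on the $1$-skeleton and on the $2$-cell, and is glued by the tautological central element of $H(\cO(\pi))$.

Now $\bR\otimes\bR=\IndPerf(BH^2)$, because Weyl modules generate. The category $\bR$ is that of $\cO(H)$-modules in it. So the colimit of $\bR$ over a circle, which is $\bR\otimes_{\bR\otimes\bR}\bR$, is the category of $\cO(H)$-modules in $\bR$. Over the $1$-skeleton we get $\cO(H^{2g})$-modules. Attaching the $2$-cell shows that $\Theta\bQ$ is the category of modules over $\cO(H^{2g})\otimes_{\cO(H)}\cO(\pi)$ in $\bR$. The functor $\Theta\bQ\to\Theta\bQ'$ is the equivalence of Proposition~\ref{p:perf}(1).
\end{proof}

\subsection{Hecke modifications}

\begin{proof}[Proof of Theorem~\ref{B}]
By Poincar\'e duality, $\BB$ is the groupoid of $Z$-gerbes on $X$. The gerbe of liftings to $G$ defines a map $\Bun_{G/Z}\to\BB$. Its fibres $\Bun^\beta$ are \'etale over $\Bun_{G/Z}$, and $\Bun^0=\Bun$. Let $\underline\cA$ be the graded category $\beta\mapsto\Sh_\cN(\Bun^\beta,\ZZ)$.

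Recall how the Hecke action is constructed; see \cite[Appendix B]{GKRV} and \cite[\S IX.2]{FS}. The geometric Satake equivalence with fusion \cite{MV} sends representations of $H^I$ to perverse sheaves on the local Hecke groupoid of $G/Z$ over $X^I$. It is exact, monoidal and functorial in $I$. These are statements about ordinary categories, and convolution supplies all higher coherences. The action extends from representations to $\bR^{\otimes I}$.

This construction takes place over $\BB$. Indeed, a modification at points $x_i$ identifies the two gerbes of liftings away from the $x_i$. Their difference is a gerbe supported at these points, and such gerbes form a discrete group. On the support of the Satake sheaf of a representation of degree $(a_i)\in Z^I$, the difference is $\sum a_ix_i$. By discreteness, this identification involves no choice and is compatible with composition and with collision of points. So such a representation gives functors from sheaves on $\Bun^\beta$ to sheaves on $\Bun^{\beta+\sum a_ix_i}$.

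These functors preserve nilpotence and are locally constant in $(x_i)$ by \cite[\S\S5.2, 6.1]{NY}. That theorem allows arbitrary coefficients. Its proof is an estimate for the Lagrangian correspondences of resolved Hecke stacks, so it is unchanged by the \'etale maps $\Bun^\beta\to\Bun_{G/Z}$.

Thus $\bigotimes_i\bR_{x_i}$ acts on $\underline\cA$, functorially in $(x_i)_{i\in I}$. Passing to the colimit, $\bQ$ acts on $\underline\cA$. Hence $\bQ(0)=\IndPerf(\Loc)$ acts on $\underline\cA(0)=\cA$. Representations of degree zero are those of $\dG$, and they act by the Hecke functors for $G$. Over a field of characteristic zero, these functors with their fusion structure determine the action \cite[Remark 1.3.3]{NY}, so we recover the action of \cite{NY}.
\end{proof}

\begin{lemma}\label{l:centre}
The line bundles $L_\gamma$ act through translation by $Z$-torsors on $X$. The $\sC$-linear structure on $\cA$ given by $\Loc\to\Spec\sC$ is the one given by the action of $BZ(G)$.
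\end{lemma}

\begin{proof}
Both $L_\gamma$ and $\ZZ[Z]$ come from the unit graded category. Its value at $0$ acts through the loop group $\Omega\BB=\Bun_Z$, that is, by translations. The algebra $\sC^\circ$ comes from the characters of $H$. These act by translation through the Abel--Jacobi maps $X\to\Bun_{Z^\circ}$. By Dold--Thom, these maps identify $C_*(X,X_*(Z^\circ))$ with the homotopy type of $\Bun_{Z^\circ}$, and its part in homological degree two with $BZ^\circ$.
\end{proof}

\section{The Whittaker sheaf and Hecke eigensheaves}

\subsection{The Whittaker functional}\label{ss:whit}

Choose a Borel subgroup with unipotent radical $N$, and a square root of $\omega_X$. Let $p:\Bun_N^\omega\to\Bun$ be the stack of Borel bundles with induced torus bundle $\rho^\vee(\omega_X)$. Let $f:\Bun_N^\omega\to\AA^1$ be the sum of the simple extension classes. Put
\[
\Wh(\cF)=\Hom(f^*\Psi_1,p^!\cF)[\dim\Bun-\dim\Bun_N^\omega].
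\]
On $\cA$ this functor preserves colimits. It is corepresented by a compact object $W$, a shift of $\sP(p_!f^*\Psi_1)$. We use the following three theorems.

(W1) For any field $k$, the functor $\Wh$ is $t$-exact on $\cA_k$ (Nadler--Taylor \cite{NT}).

(W2) For $E=\overline\QQ_p$ there is a $\Perf(\Loc_E)$-linear equivalence $\cA_E\simeq\IndCoh_{\mathrm{Nilp}}(\Loc_E)$ that takes $W$ to a shift of $\cO$ \cite{GLC}.

(W3) Every \'etale $\dG(\overline\QQ_p)$-local system on $X$ is the eigenvalue of a nonzero ind-constructible \'etale Hecke eigensheaf with nilpotent singular support. This follows from the \'etale Langlands equivalence over $\CC$ (Gaitsgory--Raskin \cite[\S2]{GR}).

\subsection{Tilting Hecke functors}

The next proof adapts an argument of F{\ae}rgeman and Raskin \cite{FR}. Taylor \cite{Ta} proves closely related exactness statements with integer coefficients.

\begin{prop}\label{p:tilt}
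For every tilting bundle $\cV$, the object $\cV*W$ lies in $\cP$.
\end{prop}

\begin{proof}
Translations are $t$-exact, and duals of tilting modules are tilting. By Lemmas~\ref{l:proj} and \ref{l:centre}, it suffices to show that $\Wh(T*-)$ is $t$-exact on $\cA_k$, for $T$ tilting and $k$ a prime field. Hecke functors have finite amplitude. So by (W1) it suffices to show that $\Wh$ kills ${}^pH^i(T*\cF)$ for $\cF$ perverse and $i\ne0$.

Call a complex on $S\times\AA^1$ \emph{negligible} if it is constant along $\AA^1$. Call it \emph{almost perverse} if its ${}^pH^i$ is negligible for all $i\ne0$.

Let $z$ be a coordinate at the Hecke point. Let $J$ be the conjugate by $z^{-\rho^\vee}$ of the preimage of $N$ in $G[[z]]$. Its orbits on the affine Grassmannian $\Gr$ are affine spaces. The orbit of the base point is $S_0=(J\cap N((z)))/N[[z]]$. The sum of the residues of the simple root coordinates is a function $\psi$ on $S_0$. Let $\cK_1$ be the $*$-extension to $\Gr\times\AA^1$ of the constant perverse sheaf on the graph of $\psi$. Let $\cK_T$ be its convolution with the Satake sheaf of $T$.

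For every $J$-orbit $S$, the $*$- and $!$-restrictions of $\cK_T$ to $S\times\AA^1$ are almost perverse. Indeed, this statement about constructible complexes can be checked after reduction to a large characteristic \cite[\S6.1]{BBD}, and for $G$ adjoint. There, take the Fourier transform along $\AA^1$ and restrict to nonzero frequencies. This is $t$-exact, commutes with both restrictions, and kills exactly the negligible complexes. It turns $\cK_T$ into the image of $T$ under the Iwahori--Whittaker equivalence of \cite{BGMRR}. That image is a tilting perverse sheaf, so its restrictions to orbits are perverse. (A Betti version of the equivalence is in \cite{Sa}.)

Put level structure of order $n\gg0$ at the Hecke point. For $\cK$ on $\Gr\times\AA^1$ supported over a projective variety $\bar S\subset\Gr$, let $a:\Bun_n\times\bar S\to\Bun$ be the regluing map. Define
\[
\Av_\cK(\cF)=\pr_*(a^*\cF\otimes\cK)[\dim G_n]\in\Sh(\Bun_n\times\AA^1).
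\]
The map $(a,\pr):\Bun_n\times\bar S\to\Bun\times\bar S$ is smooth of relative dimension $\dim G_n$. Filter $\cK_T$ by $!$-extensions from orbits, and also by $*$-extensions. The orbits are affine, so Artin vanishing \cite[10.3.17]{KS} shows that $\Av_{\cK_T}$ takes perverse sheaves to almost perverse ones. Moreover $\Av_{\cK_1}(T*\cF)=\Av_{\cK_T}(\cF)$, up to replacing $T$ by its dual according to conventions. Therefore $\Av_{\cK_1}(\cF')$ is negligible for $\cF'={}^pH^i(T*\cF)$ and $i\ne0$.

Let $\Bun_{N,n}^\omega$ be $\Bun_N^\omega$ with level structure of order $n$. Regluing restricts to a map $a_N:\Bun_{N,n}^\omega\times S_0\to\Bun_N^\omega$. This is a fibration in affine spaces, and $f\circ a_N=f\pm\psi$. By base change, $f_*p^!\cF'$ is obtained, up to shift, by $!$-pulling $\Av_{\cK_1}(\cF')$ back to $\Bun_{N,n}^\omega\times\AA^1$ and pushing forward along $(y,t)\mapsto f(y)\pm t$. So it is constant on $\AA^1$, and $\Wh(\cF')=0$.
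\end{proof}

\subsection{Integrality}

By (W2), $H^0\End(W)\otimes\QQ=H^0(\Loc_\QQ,\cO)$. So an element of $H^0\End(W)$ can be evaluated at local systems in characteristic zero.

\begin{lemma}\label{l:int}
Let $F$ be a finite extension of $\QQ_p$, and let $\sigma\in\Loc(\cO_F)$ have irreducible generic fibre. Then $\alpha(\sigma)\in\cO_F$ for all $\alpha\in H^0\End(W)$.
\end{lemma}

\begin{proof}
Being integral, $\sigma$ is an \'etale local system. Let $\cF$ be a simple perverse subquotient of the eigensheaf given by (W3). Excursion operators act on it through their values at $\sigma$. They span $H^0(\Loc_\QQ,\cO)$ and are compatible with passage to the analytic topology.

The sheaf $\cF$ is the middle extension of a lisse \'etale sheaf, which has a lattice after enlarging $F$. Let $\cF_\circ$ be the analytification of the middle extension of this lattice. It is a torsion-free constructible perverse sheaf. Its microstalks are then torsion-free, so it has the same singular support as $\cF$. Thus $\cF_\circ\in\cA_{\cO_F}$.

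Under (W2), $\cF$ becomes a nonzero object supported at $\sigma$. On the irreducible locus, $\IndCoh_{\mathrm{Nilp}}$ equals $\mathrm{QCoh}$. Hence $H^i\Wh(T*\cF)\ne0$ for some $i$ and some tilting $T$. On this space $\alpha$ acts by the scalar $\alpha(\sigma)$. It preserves the image of $H^i\Wh(T*\cF_\circ)$, which is a finitely generated lattice. So $\alpha(\sigma)$ is integral.
\end{proof}

\subsection{Full faithfulness}

\begin{proof}[Proof of Theorem~\ref{C}]
Perfect complexes are dualizable and $W$ is compact. By Proposition~\ref{p:perf}(2), it suffices to show that
\[
\Gamma(\Loc,\cV)\longrightarrow\Hom(W,\cV*W)
\]
is an isomorphism over $\ZZ$ for each tilting bundle $\cV$. This map is $\sC$-linear by Lemma~\ref{l:centre}. Its cone $C$ is connective by Propositions~\ref{p:perf}(3) and \ref{p:tilt}, and $C\otimes\QQ=0$ by (W2).

Let $k=\overline\FF_p$ and $\zeta\in\pi(k)$. Tensoring with $k_\zeta$ gives
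\[
\iota_\cV:\Gamma(Y_\zeta/K,\cV)\longrightarrow\Hom(W,\cV*W)\otimes_\sC k_\zeta .
\]
The source lies in degree zero, since it is connective and $Y_\zeta$ is classical. The target lies in degree zero by Propositions~\ref{p:flat} and \ref{p:tilt}. We claim that $\iota_\cV$ is injective.

First let $\cV=\cO$. Take a point $\bar\sigma\in Y_\zeta(k)$ with a lift $\sigma$ as in Lemma~\ref{l:irr}(2). By Lemma~\ref{l:int}, evaluation at $\sigma$ can be reduced modulo the maximal ideal. This shows that evaluation at $\bar\sigma$ factors through $\iota_\cO$. Such points are dense in the reduced scheme $Y_\zeta$, so $\iota_\cO$ is injective. For general $\cV$ and a section $s\ne0$, choose $s'$ by Lemma~\ref{l:irr}(3). The morphism $s':\cV\to\cO$ over $Y_\zeta/K$ carries $\iota_\cV(s)$ to $\iota_\cO(\langle s',s\rangle)\ne0$. This proves the claim.

Thus $C\otimes_\sC k_\zeta$ lies in degree zero. Put $C'=C\otimes_{\sC^\circ}\ZZ$. The module $k[Z]$ has a finite filtration with quotients $k_\zeta$, so $C'\otimes\FF_p$ lies in degree zero for every $p$. As $C'$ is connective, all its cohomology groups are torsion-free. They vanish rationally, so $C'=0$. Finally $\sC^\circ$ is connective with $H^0=\ZZ$, so $C$ and $C'$ have the same top cohomology. Hence $C=0$.
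\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
Part (1) is the case $\cV=\cO$; the retraction evaluates a central element on $W$. For (2), the functor $\sigma^*$ on $\IndPerf(\Loc_E)$ has a continuous right adjoint $\sigma_*$ satisfying the projection formula. Hence $(\sigma_*E)*W$ is a Hecke eigensheaf with eigenvalue $\sigma$. By Theorem~\ref{C}, its Whittaker coefficient is $\Hom(\cO,\sigma_*E)=E$.
\end{proof}

\end{document}
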